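# Big Ramsey degrees of free amalgamation classes in higher arity

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $r\ge3$, we prove that a free amalgamation class of $r$-uniform hypergraphs has finite big Ramsey degrees exactly when it forbids nothing or forbids one complete hypergraph. In particular, the generic tetrahedron-free 3-uniform hypergraph has finite big Ramsey degrees. More generally, we decide finiteness for every finitely constrained free amalgamation class that is monotone, or whose non-unary relations are injective and of one arity. The upper bounds extend Dobrinen's forcing on coding trees to complexes of types. The lower bounds come from an oscillation colouring.

## 1. Introduction

Languages are finite and relational. An *edge* of a structure is the set of entries of a tuple in one of its relations. A *free amalgamation class* $\mathcal K$ is a class of finite structures, not all empty, closed under isomorphism, induced substructures and free amalgams. Its Fraïssé limit $\mathbf K$ embeds every countable structure whose finite substructures lie in $\mathcal K$.

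A *bound* of $\mathcal K$ is a finite structure outside $\mathcal K$ whose proper induced substructures all lie in $\mathcal K$. By free amalgamation, any two points of a bound lie in a common edge. The class is *finitely constrained* if it has finitely many bounds up to isomorphism.

We say that $\mathcal K$ has *finite big Ramsey degrees* if for every $d$ there is $t$ such that every finite colouring of $[\mathbf K]^d$ takes at most $t$ values on some copy of $\mathbf K$ in $\mathbf K$. Since the language is finite, this is equivalent to the usual definition, which treats one finite substructure at a time.

### Previous results

Finiteness was proved for the Rado graph by Sauer [12] and for the Henson graphs by Dobrinen [7]. Zucker [14] proved it for all finitely constrained free amalgamation classes in binary languages, and their exact degrees were found in [2].

In higher arity, Balko, Chodounský, Hubička, Konečný and Vena [3] proved finiteness for the unconstrained 3-uniform hypergraph. Braunfeld et al. [5] treated all arities, allowing forbidden structures that are covered by a single relation. Aranda et al. [1] announced a Ramsey theorem for a restricted kind of embedding. They also conjectured that a certain class with one four-point constraint has infinite degrees. Recently Hu [8] constructed a finitely constrained free amalgamation class of maximum arity three in which a vertex has infinite degree. As he notes, this neither classifies such classes nor decides the question for a specified class of hypergraphs.

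Hubička and Konečný [9] ask which finitely constrained free amalgamation classes have finite big Ramsey degrees, and they single out 3-uniform hypergraphs with a forbidden subhypergraph. See also [2, Problem 6.3.3]. To my knowledge, for $r\geq 3$ the answer was not known for any nontrivially constrained free amalgamation class of $r$-uniform hypergraphs.

### New results

**Theorem A.** Let $r\ge3$. A free amalgamation class of $r$-uniform hypergraphs has finite big Ramsey degrees if and only if it is the class of all finite $r$-uniform hypergraphs, or the class of $K_n^{(r)}$-free ones for some $n\ge r$.

Thus forbidding the tetrahedron gives finite degrees. Forbidding the tetrahedron minus an edge, or the Fano plane, does not.

Call $\mathcal K$ *monotone* if it is closed under deleting tuples from relations. A bound is then *minimal* if deleting any one tuple puts it in $\mathcal K$. Call a structure *complete* if all its $k$-subsets are edges, where $k$ is the size of its largest edge.

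**Theorem B.** A finitely constrained monotone free amalgamation class has finite big Ramsey degrees if and only if all its minimal bounds are complete.

The class in [1, Problem 1.4] is monotone. Its one minimal bound has binary tuples $(1,0),(1,2),(1,3)$ and the ternary tuple $(0,2,3)$. This bound is not complete, so Theorem B proves the conjecture mentioned above.

**Theorem C.** Let $r\ge2$. Consider structures whose relations are unary or $r$-ary, with the latter holding only on tuples of distinct points. A finitely constrained free amalgamation class $\mathcal K$ of such structures has finite big Ramsey degrees if and only if:

> $(\dagger)$ For all one-point structures $P_1,\dots,P_r\in\mathcal K$, some $r$-point structure with points of types $P_1,\dots,P_r$ embeds in no bound of $\mathcal K$.

The "only if" parts of Theorems B and C do not need finitely many bounds. We do not compute exact degrees, and we do not classify the non-monotone classes of mixed arity.

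### Sources of the method

The main idea comes from Dobrinen's paper [6], which builds on [7] and on Harrington's forcing proof of the Halpern–Läuchli theorem. One places the vertices of the structure in a tree as *coding nodes*. One then forces with a single branch through coding nodes and many branches elsewhere. This gives a pigeonhole principle that fixes an initial segment, and so permits fusion.

We replace each level of the tree by a complex of types of tuples. Our safe extensions and dense enumeration adapt Zucker's age maps and left-dense enumerations [14]. Types of tuples appear in [1, 3, 5], and auxiliary vertices are used to bound envelopes in [5, 14]. The lower bound combines Todorcevic's oscillation method [13] with a canonisation argument in the style of [4]. For infinite degrees in infinite languages, see [10].

We write $n=\{0,\dots,n-1\}$ and $[j]=\{1,\dots,j\}$.

## 2. Upper bounds

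Fix $r\ge2$ and finite nonempty sets $\Lambda_1,\dots,\Lambda_r$, with $0\in\Lambda_j$ for $j\ge2$. A *system* is a linearly ordered set with a label $\lambda(e)\in\Lambda_{|e|}$ on each nonempty subset $e$ of size at most $r$. Embeddings preserve order and labels.

A *pattern* is a finite ordered set $F$, an integer $k=k(F)$ with $2\le k\le\min(r,|F|)$, and labels on the nonempty subsets of size at most $k$, such that **every $k$-subset has a nonzero label**. A copy of $F$ in a system is an increasing map preserving these labels. Fix a finite set $\mathcal P$ of patterns. A system is *good* if it contains no copy of a member of $\mathcal P$.

**Theorem 2.1.** There is a good system $U$ on $\omega$ with the following property. For every $d$ there is $t$ such that, for every good system $M$ on $\omega$, every finite colouring of $[U]^d$ takes at most $t$ values on some copy of $M$.

### 2.1. Complexes of types

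A *complex* is a set of *cells*, each with a size $j\ge1$. A cell $z$ of size $j$ has a *face* $z_u$ of size $|u|$ for each nonempty $u\subseteq[j]$. We require that $z_{[j]}=z$ and that faces compose as subsequences do. Different sets $u$ may give the same face. Cells of size one are *vertices*. *Maps* of complexes preserve sizes and faces.

Let $T(n)$ be the complex whose cells of size $j$ are all functions
$$t(a,u)\in\Lambda_{|a|+|u|}\qquad(a\subseteq n,\ \ \emptyset\ne u\subseteq[j],\ \ |a|+|u|\le r),$$
with the evident faces. We regard the $T(n)$ as pairwise disjoint. Write $t(a)$ for $t(a,[j])$, and $t{\restriction}m$ for the restriction to parameter sets $a\subseteq m$. A map $q:X\to T(m)$ *extends* $p:X\to T(n)$ if $n\le m$ and $q(z){\restriction}n=p(z)$ for all $z$.

Let $M$ be a system on $\omega$. A nonempty finite $x\subseteq\omega\setminus n$, listed increasingly, has a type $\operatorname{tp}(x/n)\in T(n)$, namely $(a,u)\mapsto\lambda(a\cup x_u)$. The $n$-th *coding node* is $c_n=\operatorname{tp}(\{n\}/n)$.

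For $t\in T(n+1)$, let $t^+\in T(n)$ be obtained by regarding the parameter $n$ as a new first point, of type $c_n$. This is a bijection from $T(n+1)$ onto the cells of $T(n)$ of size at least two with first vertex $c_n$. It satisfies
$$\operatorname{tp}(x/n+1)^+=\operatorname{tp}(\{n\}\cup x/n).$$

A *test* on a complex $X$ is a triple $(F,C,\gamma)$. Here $F\in\mathcal P$, the set $C$ is a nonempty final segment of $F$, and $\gamma$ is a map into $X$ from the complex of nonempty subsets of $C$ of size less than $k(F)$.

The test is an *obstruction* for $p:X\to T(n)$ if there is an increasing *witness* $h:F\setminus C\to n$ such that, for all $e\subseteq F$ with $|e|\le k(F)$ and $e\not\subseteq C$,
$$\lambda_F(e)=\begin{cases}\lambda_M(h[e])&\text{if }e\cap C=\emptyset,\\ p(\gamma(e\cap C))\,(h[e\setminus C])&\text{otherwise.}\end{cases}$$
Let $\operatorname{Obs}(p)$ be the set of obstructions. We add a superscript $M$ when the ambient system is unclear. Two facts are immediate:

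- If $q$ extends $p$, then $\operatorname{Obs}(p)\subseteq\operatorname{Obs}(q)$.
- $(F,C,\gamma)\in\operatorname{Obs}(p\varphi)$ if and only if $(F,C,\varphi\gamma)\in\operatorname{Obs}(p)$.

An extension $q$ of $p$ is *safe* if $\operatorname{Obs}(q)=\operatorname{Obs}(p)$. Safe extension is transitive. By the two facts, it survives restriction to a subcomplex and truncation to an intermediate level.

Suppose that $Y\subseteq X$ is a subcomplex, $p:X\to T(n)$, and $q:Y\to T(m)$ extends $p|Y$. Define the *zero extension* $p*q:X\to T(m)$ to be the extension of $p$ such that, for $a\not\subseteq n$,
$$(p*q)(z)(a,u)=\begin{cases}q(z_u)(a)&\text{if }z_u\in Y,\\0&\text{otherwise.}\end{cases}$$
This is a map of complexes, and it agrees with $q$ on $Y$. When $Y=\emptyset$, we call it the zero extension of $p$ to level $m$.

**Lemma 2.2.** If $q$ is a safe extension of $p|Y$, then $p*q$ is a safe extension of $p$.

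*Proof.* Let $h$ witness $(F,C,\gamma)\in\operatorname{Obs}(p*q)$. If $h$ maps into $n$, we are done. Otherwise fix $b$ with $h(b)\ge n$.

Each $u$ in the domain of $\gamma$ lies in a $k(F)$-subset $e$ of $F$ containing $b$. The label of $e$ is nonzero, so $\gamma(e\cap C)\in Y$, and hence $\gamma(u)\in Y$. Thus $\gamma$ maps into $Y$, and the test belongs to $\operatorname{Obs}(q)=\operatorname{Obs}(p|Y)\subseteq\operatorname{Obs}(p)$. ∎

In a good system, call a vertex $t\in T(n)$ *allowed* if adding a last point of type $t$ to the first $n$ points gives a good system. Zero extensions of allowed vertices are allowed, since any two points of a pattern lie in a set with nonzero label. By bookkeeping we can therefore build a good system $U$ on $\omega$ such that:

> $(*)$ For each allowed vertex $t$, there are infinitely many $\ell$ for which $c_\ell$ is the zero extension of $t$ to level $\ell$.

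Fix this $U$.

### 2.2. Strong embeddings

Let $x\subseteq\omega\setminus n$ have size $d$. Identify nonempty sets $u,v\subseteq[d]$ when $\operatorname{tp}(x_u/n)=\operatorname{tp}(x_v/n)$. The quotient is a complex with a natural injection into $T(n)$. The *state* $\operatorname{st}(x/n)$ consists of this equivalence relation and the set of obstructions of this injection.

An embedding $f$ between systems on $\omega$ is *strong* if, for all $n$ and all nonempty finite $x\subseteq\omega\setminus n$,
$$\operatorname{st}(f[x]/f(n-1)+1)=\operatorname{st}(x/n)=\operatorname{st}(f[x]/f(n)).$$
Here $f(-1)=-1$. Strong embeddings are closed under composition and pointwise limits.

**Lemma 2.3.** Let $M$ be a good system on $\omega$. Starting with $g_0=\mathrm{id}_{T(0)}$, consider the following recursion. Given $g_j:T(j)\to T(f(j-1)+1)$, choose $f(j)>f(j-1)$ and an extension $f_j:T(j)\to T(f(j))$ of $g_j$, safe in $U$, with
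$$f_j(c_j^M)=c^U_{f(j)}.$$
Then define $g_{j+1}$ by $g_{j+1}(t)^+=f_j(t^+)$. The following hold.

1. Every safe extension of $g_j$ extends to a permitted choice of $f_j$.
2. $f_j(t){\restriction}f(i)=f_i(t{\restriction}i)$ for $i\le j$.
3. The resulting $f:M\to U$ is a strong embedding, and $\operatorname{tp}(f[x]/f(j))=f_j(\operatorname{tp}(x/j))$ whenever $\min x\geq j$.

*Proof.* Deleting the first vertex in the definition of $g_{j+1}$ gives $g_{j+1}(t){\restriction}f(j)=f_j(t{\restriction}j)$. This proves (2). Induction on $j$ also gives
$$f_j(t)(f[a],u)=g_j(t)(f[a],u)=t(a,u).\tag{2.1}$$
In particular, $f_j$ and $g_j$ are injective.

We next show by induction that
$$\operatorname{Obs}^U(f_j)=\operatorname{Obs}^U(g_j)=\operatorname{Obs}^M(\mathrm{id}_{T(j)}).\tag{2.2}$$
The first equality is safety. Tests with $C=F$ are always obstructions, and at level $0$ there are no others.

Let $(F,C,\gamma)$ be a test on $T(j+1)$ with $C\ne F$, and put $b=\max(F\setminus C)$. Define a test $(F,\{b\}\cup C,\gamma^+)$ on $T(j)$ by
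$$\gamma^+(\{b\})=c_j,\qquad\gamma^+(u)=\gamma(u){\restriction}j,\qquad\gamma^+(\{b\}\cup u)=\gamma(u)^+ .$$
A witness either avoids $j$ or sends $b$ to $j$. So the original test is an obstruction for the identity exactly when one of the following holds:

- $(F,C,\gamma{\restriction}j)$ is an obstruction for $\mathrm{id}_{T(j)}$;
- $(F,\{b\}\cup C,\gamma^+)$ is such an obstruction, $\lambda_F(\{b\})=c_j(\emptyset)$, and $\lambda_F(\{b\}\cup u)=\gamma(u)(\{j\})$ for all $u$ in the domain of $\gamma$.

The same description applies in $U$ to $g_{j+1}\gamma$, with $f(j)$ in place of $j$. We have $(g_{j+1}\gamma){\restriction}f(j)=f_j\circ(\gamma{\restriction}j)$ and $(g_{j+1}\gamma)^+=f_j\gamma^+$. Hence (2.1) and the induction hypothesis give (2.2) for $j+1$.

For (1), let $g$ safely extend $g_j$. Suppose the vertex $g(c_j^M)$ is not allowed. Then some test with $C=\{\max F\}$ and value $c_j^M$ is an obstruction for $g$, and $\max F$ has the label of $j$. By (2.2), $M$ contains $F$, a contradiction. So $g(c_j^M)$ is allowed. By $(*)$ and Lemma 2.2, a suitable zero extension of $g$ is a permitted choice.

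We prove the formula in (3) by induction on $|x|$. By (2), we may assume $j=\min x$. For $x=\{j\}$ it is the condition on coding nodes. Otherwise put $x'=x\setminus\{j\}$. The induction hypothesis gives
$$\operatorname{tp}(f[x']/f(j)+1)=g_{j+1}(\operatorname{tp}(x'/j+1)),$$
and we apply $^+$ to both sides.

By this formula and (2.1), $f$ is an embedding. It is strong because $f_j$ and $g_j$ are injective and satisfy (2.2). ∎

In particular, every good system on $\omega$ embeds strongly in $U$.

### 2.3. The pigeonhole principle

**Lemma 2.4.** Let $t\in T(n)$. Working in $U$, let
$$\mathcal X=\{x:\operatorname{tp}(x/n)=t\text{ and }\operatorname{st}(x/n)=\operatorname{st}(x/\min x)\}.$$
For every finite colouring $\chi$ of $\bigcup_\ell T(\ell)$, there is a strong $f:U\to U$, fixing $n$ pointwise, such that $\chi(\operatorname{tp}(f[x]/\min f[x]))$ is the same for all $x\in\mathcal X$.

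*Proof.* Assume $\mathcal X\ne\emptyset$. Let $D\subseteq T(n)$ be the finite complex of faces of $t$. Let $v$ be the first vertex of $t$, and put $D'=D\setminus\{v\}$.

For $x\in\mathcal X$ with minimum $j$, define
$$\varphi_x:D\to T(j),\qquad \operatorname{tp}(y/n)\mapsto\operatorname{tp}(y/j)\quad(\emptyset\ne y\subseteq x).$$
Equality of the states says that $\varphi_x$ is well defined and safely extends the inclusion $\iota:D\to T(n)$. Also $\varphi_x(v)=c_j$.

**The forcing.** Put $e=|D'|$. By the Erdős–Rado theorem, choose $\kappa$ with $\kappa\to(\aleph_1)^{2e}_{\aleph_0}$.

Let $\widetilde D$ be the complex of pairs $(z,\eta)$, where $z\in D$ and $\eta$ assigns an ordinal below $\kappa$ to each member of $D'$ that is a face of $z$. Faces are formed by taking a face of $z$ and restricting $\eta$. Each $\alpha\in\kappa^{D'}$ gives an injective map $s_\alpha:D\to\widetilde D$, which pairs $z$ with the appropriate restriction of $\alpha$. All these maps send $v$ to $\tilde v=(v,\emptyset)$.

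A *condition* is a map $p:X_p\to T(\ell_p)$, where $X_p$ is a finite subcomplex of $\widetilde D$ containing $\tilde v$, and $p(\tilde v)=c_{\ell_p}$. Put $q\le p$ if $X_q\supseteq X_p$ and $q|X_p$ safely extends $p$.

By $(*)$ and Lemma 2.2, the set $L=\{\ell_p:p\in G\}$ is infinite for every generic filter $G$. Fix a name $\dot{\mathcal U}$ for a nonprincipal ultrafilter on $L$. When $s_\alpha(t)$ lies in the domain of a member of $G$, put $b_\alpha(\ell)=p(s_\alpha(t)){\restriction}\ell$ for any sufficiently strong $p\in G$.

Fix $x_0\in\mathcal X$. For each $\alpha$, choose a condition $p_\alpha\le\varphi_{x_0}s_\alpha^{-1}$ and a colour $\varepsilon_\alpha$ such that
$$p_\alpha\Vdash\ \chi(\dot b_\alpha(\ell))=\varepsilon_\alpha\text{ for }\dot{\mathcal U}\text{-almost all }\ell.$$
Write $X_\alpha$ for the domain of $p_\alpha$. Note that $p_\alpha s_\alpha$ safely extends $\iota$.

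**Claim.** There are infinite sets $H_z\subseteq\kappa$, for $z\in D'$, such that for all $\alpha,\beta\in\prod_zH_z$:

- (a) $\varepsilon_\alpha=\varepsilon$, $\ell_{p_\alpha}=\ell^*$ and $p_\alpha s_\alpha=\varphi^*$ do not depend on $\alpha$;
- (b) $p_\alpha$ and $p_\beta$ agree on $X_\alpha\cap X_\beta$;
- (c) $X_\alpha\cap s_\beta[D]\subseteq s_\alpha[D]$.

This is trivial if $e=0$. Otherwise order $D'$, and identify increasing functions $\alpha$ with $e$-subsets of $\kappa$. Let $S_\alpha$ be the finite set of ordinals occurring in $X_\alpha$, and let $S_\alpha(i)$ be its $i$-th element. The *shape* of $\alpha$ is obtained from $(\varepsilon_\alpha,\ell_{p_\alpha},p_\alpha,\alpha)$ by replacing each index ordinal $S_\alpha(i)$ by $i$. There are countably many shapes.

Colour each $2e$-subset of $\kappa$ as follows. For every pair $\alpha,\beta$ of its $e$-subsets, specified by position, record their shapes and the set $\{(i,i'):S_\alpha(i)=S_\beta(i')\}$. Take a homogeneous set $H$ of order type $\omega_1$. For $\alpha,\beta\subseteq H$, these data depend only on the relative order of the entries of $\alpha$ and $\beta$. Choose the $H_z$ to be successive subsets of $H$ of type $\omega$, with a member of $H$ between any two of their elements. Equality of shapes gives (a).

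Suppose $\alpha,\beta\in\prod_z H_z$ and $S_\alpha(i)=S_\beta(i')$. Choose $\delta\subseteq H$ with $\delta(z)=\alpha(z)$ when $\alpha(z)=\beta(z)$, and with $\delta(z)$ strictly between them otherwise. The pairs $(\alpha,\beta)$, $(\alpha,\delta)$ and $(\delta,\beta)$ have the same relative order. Hence
$$S_\delta(i')=S_\alpha(i)=S_\beta(i')=S_\delta(i),$$
so $i=i'$. Thus a common ordinal has the same position in $S_\alpha$ and in $S_\beta$. Equality of shapes now gives (b). It also shows that $\beta(z)\in S_\alpha$ implies $\beta(z)=\alpha(z)$, which gives (c). The claim is proved.

**The construction.** We use Lemma 2.3 with $M=U$. For $j<n$, take $f(j)=j$ and $f_j=\mathrm{id}$.

At a stage $j\ge n$, first choose a provisional permitted value $g:T(j)\to T(\ell)$ for $f_j$. If $j=n$, choose it to extend $\mathrm{id}_{T(n)}*\varphi^*$, which is safe by Lemma 2.2. The final $f_j$ will extend $g$. By Lemma 2.3(2), at every stage $j\ge n$ we then have
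$$g(y){\restriction}\ell^*=\varphi^*(y{\restriction}n)\quad\text{whenever }y{\restriction}n\in D.\tag{2.3}$$

Let $\Sigma=\{\varphi_x:x\in\mathcal X,\ \min x=j\}$. This is a finite set. If it is empty, put $f_j=g$.

Otherwise let $Y=\bigcup_{\varphi\in\Sigma}\varphi[D]\subseteq T(j)$. For each $z\in D'$, assign distinct ordinals $\rho(y)\in H_z$ to the cells $y\in Y$ with $y{\restriction}n=z$. Put $\alpha_\varphi(z)=\rho(\varphi(z))$.

The cell $\varphi(z)$ determines $z$ and the values of $\varphi$ on all faces of $z$. The only cell of $Y$ above $v$ is $c_j$. Consequently
$$\theta(\varphi(z))=s_{\alpha_\varphi}(z)$$
defines an injective map $\theta:Y\to\widetilde D$.

By (b), $p=\bigcup_{\varphi\in\Sigma}p_{\alpha_\varphi}$ is a map of complexes. By (a) and (2.3), $g\theta^{-1}$ extends $p|\theta[Y]$. Define
$$q=p*(g\theta^{-1}).$$
This is a condition, since $q(\tilde v)=g(c_j)=c_\ell$.

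We check that $q\le p_\alpha$ for each $\alpha=\alpha_\varphi$. By (c), $X_\alpha\cap\theta[Y]=s_\alpha[D]$. Hence $q|X_\alpha=p_\alpha*(q|s_\alpha[D])$. By (2.2),
$$\operatorname{Obs}(qs_\alpha)=\operatorname{Obs}(g\varphi)=\operatorname{Obs}(\varphi)=\operatorname{Obs}(\iota)=\operatorname{Obs}(p_\alpha s_\alpha).$$
Lemma 2.2 now gives $q\le p_\alpha$.

So $q$ forces that, for $\dot{\mathcal U}$-almost all $\ell'\in L$, all the finitely many cells $\dot b_{\alpha_\varphi}(\ell')$ have colour $\varepsilon$. Hence there are $q'\le q$ and $\ell'$ with $\ell\le\ell'\le\ell_{q'}$ such that
$$q'(\tilde v){\restriction}\ell'=c_{\ell'},\qquad \chi\big(q'(s_{\alpha_\varphi}(t)){\restriction}\ell'\big)=\varepsilon\quad(\varphi\in\Sigma).$$
These are statements about objects of the ground model.

The map $(q'\theta){\restriction}\ell'$ safely extends $g|Y$. Put $f(j)=\ell'$ and $f_j=g*((q'\theta){\restriction}\ell')$. This is a permitted choice by Lemma 2.2.

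Finally, let $x\in\mathcal X$ have minimum $j$. By Lemma 2.3(3), $\operatorname{tp}(f[x]/f(j))=f_j(\varphi_x(t))$, and this cell has colour $\varepsilon$. ∎

### 2.4. Fusion

For $E=\{e_0<\dots<e_{d-1}\}$, put $E_i=\{e_i,\dots,e_{d-1}\}$ and $e_{-1}=-1$. Call $E$ *closed* if
$$\operatorname{st}(E_i/e_{i-1}+1)=\operatorname{st}(E_i/e_i)\qquad\text{for all }i<d.$$
Strong embeddings send closed sets to closed sets.

**Lemma 2.5.** For every finite colouring $\chi$ of the closed $d$-subsets of $U$, there is a strong $f:U\to U$ such that $\chi(f[E])$ depends only on the isomorphism type of the closed set $E$.

*Proof.* Call $\chi$ *$i$-canonical* if $\chi(E)$ depends only on $E\setminus E_i$ and $\operatorname{tp}(E_i/e_{i-1}+1)$. Every colouring is $d$-canonical, and we want a $0$-canonical one. It suffices to take an $(i+1)$-canonical $\chi$ and find a strong $g$ such that $E\mapsto\chi(g[E])$ is $i$-canonical.

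List all triples $(a_m,n_m,t_m)$, $m\ge1$, where $a_m\in[\omega]^i$, $n_m=\max a_m+1$, and $t_m\in T(n_m)$ has size $d-i$. If $i=0$, take $n_m=0$. Each value of $n_m$ occurs finitely often, so we may make $n_m$ nondecreasing.

We define strong embeddings $g^m=f^1\circ\dots\circ f^m$, starting with $g^0=\mathrm{id}$. Consider the closed $d$-sets $a_m\cup x$ with $x\subseteq\omega\setminus n_m$. The colour $\chi(g^{m-1}[a_m\cup x])$ depends only on $\operatorname{tp}(x/\min x)$. Indeed, suppose $x$ and $x'$ have the same minimum $e$ and the same type over $e$. Preservation of $\operatorname{st}(x\cup x'/e)$ shows that their images have the same type over $g^{m-1}(e)$, and $\chi$ is $(i+1)$-canonical.

Extend this colouring of types arbitrarily to all cells. Let $f^m$ be given by Lemma 2.4 for this colouring and $t_m$.

Since $f^m$ fixes $n_m$ pointwise, the sequence $g^m$ either terminates or converges pointwise. Let $g$ be its last term or its limit.

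Let $E=a_m\cup x$ be closed, with $\operatorname{tp}(x/n_m)=t_m$. Then $g[E]=g^m[a_m\cup h[x]]$ for a strong $h$ fixing $n_m$ pointwise. The set $a_m\cup h[x]$ is closed, and $\operatorname{tp}(h[x]/n_m)=t_m$. So $\chi(g[E])$ is the colour fixed at step $m$. ∎

### 2.5. Envelopes

**Lemma 2.6.** For each $d$ there is $R(d)$ with the following property. Every good system $M$ on $\omega$ embeds in a good system $M^*$ of order type $\omega$ in which each $d$-subset of $M$ lies in a closed set of size at most $R(d)$.

*Proof.* Let $N\ge r$ bound the sizes of the patterns. For each nonempty $a\subseteq M$ of size at most $N$, insert a *block* $B_a$ of $|a|$ consecutive new points. Place it before $\max a$ and after all earlier points of $M$. The resulting order has type $\omega$, and we identify it with $\omega$.

Let $a^\uparrow$ be the set of points of $M$ above $\max a$. Label the subsets of $B_a\cup a^\uparrow$ so that the increasing bijection
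$$\pi_a:B_a\cup a^\uparrow\to a\cup a^\uparrow$$
is an isomorphism. Keep the labels of $M$, and give all remaining sets label $0$. This defines $M^*$.

Call a set *linked* if any two of its points lie in a subset of $M^*$ with nonzero label. A linked set is contained in $M$ or in some $B_a\cup a^\uparrow$. Copies of patterns are linked, so $M^*$ is good.

Fix $A\in[M]^d$. Call a point $\ell\notin A$ below $\max A$ *critical* if there is a linked $w\subseteq\ell+1$, with $|w|\le N$, such that no $w'\subseteq\ell$ satisfies
$$w'\cup A_{>\ell}\cong w\cup A_{>\ell}.$$
Critical points with the same set $A_{>\ell}$ give different isomorphism types. So there are at most $dS$ critical points, where $S$ is the number of isomorphism types of systems of size at most $N+d$.

No point $\ell$ of $M$ is critical. To see this, let $w$ be linked with maximum $\ell$ and $|w|\le N$. If $w\subseteq M$, put $a'=w$. Otherwise $w\subseteq B_a\cup a^\uparrow$ with $\ell\in a^\uparrow$, and we put $a'=\pi_a[w]$. In both cases $\max a'=\ell$, and $w'=B_{a'}$ works.

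Let $E$ be the union of $A$ and all blocks containing a critical point. Then $|E|\le R(d):=d+NdS$ and $\max E=\max A$. To show that $E$ is closed, take $\ell\notin E$ below $\max E$ and put $x=E_{>\ell}$. It suffices to prove
$$\operatorname{st}(x/\ell)=\operatorname{st}(x/\ell+1).$$

The set $x\setminus A$ consists of whole blocks above $\ell$. Hence every labelled set meeting both $x\setminus A$ and $\ell+1$ has label $0$. Since $\ell$ is not critical, for each linked $w\subseteq\ell+1$ of size at most $N$ there is therefore $w'\subseteq\ell$ with $w'\cup x\cong w\cup x$.

Suppose two subsets of $x$ of equal size have different types over $\ell+1$, and let $w$ be a parameter set on which they differ. If $w$ is empty, they already differ over $\ell$. Otherwise one of the two labels is nonzero. Then $w$ is linked, and $w'$ distinguishes the types over $\ell$. So the two equivalence relations agree.

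The range $w$ of a witness to an obstruction is also linked, because any two points of $F$ lie in a $k(F)$-set with nonzero label. Replacing $w$ by $w'$ gives a witness below $\ell$. So the obstructions agree too. ∎

*Proof of Theorem 2.1.* Let $\chi$ colour $[U]^d$. Colour each closed set of size at most $R(d)$ by the list of $\chi$-colours of its $d$-subsets, indexed by position. Applying Lemma 2.5 once for each size gives a strong $f$ such that the list for $f[E]$ depends only on the isomorphism type of the closed set $E$.

Let $g:M^*\to U$ be strong. For $A\in[M]^d$, choose a closed $E\supseteq A$ by Lemma 2.6. Then $\chi(fg[A])$ is determined by the isomorphism type of $E$ and the position of $A$ in $E$. The number of possibilities is bounded independently of $\chi$ and $M$. ∎

## 3. Lower bounds

Let $\mathcal K$ be any free amalgamation class, with limit $\mathbf K$ on $\omega$. Fix $s\ge2$ and new points $\bar x=\{x_1,\dots,x_s\}$.

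A *full type* over a structure $P$ is a structure on $P\cup\bar x$ that extends $P$ and has all its finite substructures in $\mathcal K$. An *$i$-th face type* is defined in the same way on $P\cup\bar x\setminus\{x_i\}$. A *boundary* is a sequence $(p_1,\dots,p_s)$, where $p_i$ is an $i$-th face type and the $p_i$ agree on their overlaps.

A full type $q$ has a boundary $\partial q$, and we say that $q$ *fills* $\partial q$. Let $q$ be a full type over $A\subseteq P$. A boundary over $P$ *kills* $q$ if none of its fillings extends $q$. Killing persists when the boundary is extended to more parameters.

**Definition.** A *switch* consists of a finite structure $A\cup\{b\}$, a full type $q$ over $A$, and four boundaries
$$p^{\varepsilon\delta}=(p_1^\varepsilon,p_2^\delta,p_3,\dots,p_s)\qquad(\varepsilon,\delta\in\{0,1\})$$
over $A\cup\{b\}$, all restricting to $\partial q$ over $A$, such that:

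- **(S1)** $p^{11}$ kills $q$, and the other three boundaries do not.
- **(S2)** Some full type $q'$ over $A$ induces the same structure on $\bar x$ as $q$, and is killed by none of the four boundaries.

**Theorem 3.1.** If $\mathcal K$ has a switch, then some colouring $[\mathbf K]^{2s+2}\to\omega$ takes every positive value on every copy of $\mathbf K$. Hence $\mathcal K$ does not have finite big Ramsey degrees.

The last assertion follows by reducing the colouring modulo arbitrarily large integers. The rest of this section proves the first assertion.

### 3.1. The colouring

List the full types over finite subsets of $\mathbf K$ as $q_0,q_1,\dots$. Let $\beta$ be a boundary over the initial segment $n$ of $\mathbf K$. We call $n$ its *level*.

Let $\tau_\beta(i)$ be the least $m\le n$ such that $m$ contains the parameters of $q_i$ and $\beta{\restriction}m$ kills $q_i$. Put $\tau_\beta(i)=\infty$ if there is no such $m$. With $\max\emptyset=0$, define
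$$\rho_\beta(i)=\max\{\tau_\beta(i'):i'\le i,\ \tau_\beta(i')<\infty\},\qquad R(\beta)=\{\rho_\beta(i):i\in\omega\}.$$

Write a $(2s+2)$-set as $v<w<\bar y<\bar z$, where $\bar y$ and $\bar z$ are increasing $s$-tuples. Let $\beta$ and $\gamma$ be the boundaries of their types over the initial segment $w$. List
$$(R(\beta)\mathbin\triangle R(\gamma))\cap[0,v]$$
increasingly, and mark each element by which of the two sets contains it. The colour is the number of maximal runs of equal marks.

Fix a copy $K'\subseteq\mathbf K$ of $\mathbf K$. We show that every positive colour occurs in $K'$.

### 3.2. A tree of boundaries realised in $K'$

Let $W$ consist of disjoint copies $A_m$ of $A$, for $m\in\omega$, and points $b_{ml}$, for $m,l\in\omega$. Each $A_m\cup\{b_{ml}\}$ is a copy of $A\cup\{b\}$, and there are no other relations. By free amalgamation we may assume $W\subseteq K'$.

Let $Q$ be the space of finite subsets of $\omega\times\omega$, with the topology inherited from $2^{\omega\times\omega}$. Put $p_i^0=p_i^1=p_i$ for $i\ge3$. For $S\in Q$, let $p_i(S)$ be the following $i$-th face type over $W$. Over $A_m\cup\{b_{ml}\}$ it copies $p_i^1$ if $(m,l)\in S$, and $p_i^0$ otherwise. It has no other relations.

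We shall use this observation:

> **(F)** If $S_1\cap S_2$ contains no pair with first coordinate $m$, then $(p_i(S_i))_{i\le s}$ has a filling that copies $q$ over $A_m$.

To prove it, use a filling extending $q$ over each $A_m\cup\{b_{ml}\}$, by (S1). For $m'\ne m$, use a filling extending $q'$ over each $A_{m'}\cup\{b_{m'l}\}$, by (S2). Amalgamate these freely, first over each set $A_{j}\cup\bar x$ and then over $\bar x$.

**Lemma 3.2.** There are $i$-th face types $\Phi_i(S)$ over $\mathbf K$, extending $p_i(S)$, with the following property. For every filling $\tilde q$ of $(p_i(S_i))_{i\le s}$ and every $n$, some increasing tuple in $K'\setminus n$ realises $\tilde q$ over $W\cap n$ and has boundary $(\Phi_i(S_i){\restriction}n)_{i\le s}$ over $n$.

*Proof.* The spaces of face types over $\mathbf K$ are compact. The requirements for a given $n$, including agreement with $p_i(S)$ over $W\cap n$, are closed conditions. They imply the requirements for smaller $n$. So it suffices to treat one $n$ and finitely many fillings.

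Choose a finite $P$ with $W\cap n\subseteq P\subseteq W$ over which distinct faces of these fillings remain distinct. Regard the extensions of $P$ in $\mathcal K$ as structures on their new points, with a relation symbol for each way of substituting parameters from $P$ into some, but not all, places of a relation. They form a free amalgamation class $\mathcal K_P$ in a finite language.

Let $B\in\mathcal K_P$ be the free amalgam of the given fillings restricted to $P$. Order $B$ so that each of these $s$-tuples is increasing.

The Nešetřil–Rödl theorem [11] says that the linearly ordered members of a free amalgamation class form a Ramsey class. Apply it once for each ordered isomorphism type of size $s-1$. For any fixed number of colours, this gives an ordered $C\in\mathcal K_P$ such that every colouring of $[C]^{s-1}$ depends only on the ordered isomorphism type on some copy of $B$.

Embed $C$ increasingly in $K'\setminus n$ over $P$. This is possible because each one-point extension has infinitely many realisations in $K'$. Colour the increasing $(s-1)$-tuples of $C$ by their types over $n$ in $\mathbf K$.

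On the resulting copy of $B$, the type of a face over $P$ determines its type over $n$. Extend these types freely to $\mathbf K$ to obtain the required values $\Phi_i(S)$. For all other $(i,S)$, take any extension of the restriction of $p_i(S)$ to $W\cap n$. ∎

For an $i$-th face type $t$ over $n$, let $V_i(t)$ be the interior of the closure of $\{S\in Q:\Phi_i(S){\restriction}n=t\}$. Then:

> **(D)** If $G\subseteq V_i(t)$ is nonempty and open, and $n'\ge n$, there is $S\in G$ such that $t'=\Phi_i(S){\restriction}n'$ extends $t$ and $S\in V_i(t')$.

Indeed, as $t'$ ranges over the extensions of $t$, the finitely many sets $\{S\in G:\Phi_i(S){\restriction}n'=t'\}$ have dense union in $G$. One of them is therefore dense in a nonempty open $G'\subseteq G$. Any of its members in $G'$ works.

Let $\mathcal T$ consist of the sequences $(t_1,\dots,t_s)$ of face types over a common initial segment, with every $V_i(t_i)$ nonempty. Under restriction, $\mathcal T$ is a nonempty tree with finite levels. By (D), every node extends to every higher level.

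**Lemma 3.3.** Let $\beta\in\mathcal T$ have level $n$.

1. Arbitrarily far out in $K'$ there are increasing tuples whose type over $n$ has boundary $\beta$.
2. For some $j$, the finite values of $\tau_{\beta'}(j)$, over extensions $\beta'\in\mathcal T$ of $\beta$, are unbounded.

*Proof.* Write $\beta=(t_i)_i$. Choose nonempty basic open sets $G_i\subseteq V_i(t_i)$, each prescribing finitely many coordinates. Choose $m$ so that no coordinate $(m,l)$ is prescribed. Let $q_j$ be the copy of $q$ over $A_m$. Take any $n'\ge n$ with $A_m\subseteq n'$.

Apply (D) to $G_1$, obtaining $S_1$ and $t_1'$. Since $S_1$ is finite, the set
$$\{S\in G_2: S\cap S_1\cap(\{m\}\times\omega)=\emptyset\}$$
is nonempty and open. Apply (D) to this set, and to $G_3,\dots,G_s$, obtaining the remaining $S_i$ and $t_i'$.

Then $\beta'=(t_i')_i\in\mathcal T$ extends $\beta$. By (F) and Lemma 3.2, an increasing tuple in $K'\setminus n'$ has boundary $\beta'$ and realises $q_j$. This proves (1), and it shows that $\beta'$ does not kill $q_j$.

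For large $l$, all the open sets $\{S\in V_i(t_i'):(m,l)\in S\}$ are nonempty. Apply (D) to them at a level $n''>\max(n',b_{ml})$. We get an extension $\beta''\in\mathcal T$ of $\beta'$ that copies $p^{11}$ over $A_m\cup\{b_{ml}\}$. Thus $n'<\tau_{\beta''}(j)\le n''$. As $n'$ can be arbitrarily large, (2) follows. ∎

### 3.3. Oscillation

In this subsection all extensions are taken in $\mathcal T$. Call $\beta$ *ready with index $j$* if $j$ satisfies Lemma 3.3(2) for $\beta$, and $\tau_{\beta'}(i)=\tau_\beta(i)$ for all $i<j$ and all extensions $\beta'$ of $\beta$.

Every node $\beta$ has a ready extension. Take the least $j$ satisfying Lemma 3.3(2). The finite values $\tau_{\beta'}(i)$, for $i<j$ and $\beta'$ extending $\beta$, are bounded by some $n$. We may take $n$ to be at least the level of $\beta$. One of the finitely many extensions of $\beta$ to level $n$ still has unbounded finite values for $j$ above it. That extension is ready.

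Now let $\beta$ be ready, with index $j$ and level $n$, and let $m\ge n$. Choose a ready extension $\beta'$, of level $n'$, with $m<\tau_{\beta'}(j)\le n'$. We call this *delaying $\beta$ past $m$*.

Let $\gamma$ be any extension of $\beta'$. For $i<j$ we have $\rho_\gamma(i)=\rho_\beta(i)\le n$. Also $\rho_\gamma(j)=\tau_{\beta'}(j)$, and $\rho_\gamma$ is nondecreasing. Therefore
$$R(\gamma)\cap[0,n]=\{\rho_\beta(i):i<j\},\qquad R(\gamma)\cap(n,m]=\emptyset,\qquad R(\gamma)\cap(m,n']\ne\emptyset.\tag{3.1}$$

Fix $h\ge1$. We construct ready nodes $\beta_i$ of levels $n_i$. Start with any ready $\beta_0=\beta_1$. For $i=2,\dots,h+1$, obtain $\beta_i$ by delaying $\beta_{i-2}$ past $n_{i-1}$.

Choose $v\in K'$ above $n_{h+1}$, and delay both $\beta_h$ and $\beta_{h+1}$ past $v$. Extend the two resulting nodes to a common level $w\in K'$ with $w>v$. Name the extensions $\gamma_0$ and $\gamma_1$, so that $\gamma_{i\bmod2}$ extends $\beta_i$.

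By (3.1), the following hold.

- The sets $R(\gamma_0)$ and $R(\gamma_1)$ agree on $[0,n_1]$.
- For $2\le i\le h+1$, the interval $(n_{i-1},n_i]$ meets $R(\gamma_{i\bmod2})$ and misses the other set.
- Both sets miss $(n_{h+1},v]$.

By Lemma 3.3(1), there are increasing tuples $w<\bar y<\bar z$ in $K'$ with boundaries $\gamma_0$ and $\gamma_1$. The set $\{v,w\}\cup\bar y\cup\bar z$ has colour $h$. This proves Theorem 3.1. ∎

## 4. Proofs of the main theorems

For the upper bounds, it suffices to identify the good systems with the linearly ordered structures whose finite substructures lie in $\mathcal K$, in a way that respects substructures. Then $U$, without its order, embeds in $\mathbf K$. We pull a colouring of $[\mathbf K]^d$ back to $U$ and apply Theorem 2.1, with $M$ an enumeration of $\mathbf K$. In both applications, $\Lambda_1$ is the set of one-point isomorphism types in $\mathcal K$.

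### Proof of Theorem B

*Sufficiency.* Let $r\geq 2$ bound the arities. Label an ordered set $e$ of size at least two by the relation tuples whose set of entries is exactly $e$, recorded by position. The label $0$ means that there are none.

Let $F$ be a minimal bound with at least two points and largest edge size $k$. Take as patterns, with parameter $k$, all orderings of all structures obtained from $F$ by adding tuples with at most $k$ distinct entries, keeping the one-point types in $\Lambda_1$. These are patterns because $F$ is complete.

A finite structure lies outside $\mathcal K$ exactly when it contains a minimal bound as a not necessarily induced substructure. So the good systems are the required ones.

*Necessity.* Let $F$ be a minimal bound that is not complete, with largest edge size $k$. Any two $k$-sets are connected by a sequence of one-point exchanges. So there are an edge $e$ and a non-edge $e'$, both of size $k$, with $e'\setminus e=\{b\}$. The set $e'$ is contained in no edge.

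Choose a minimal $\bar x\subseteq e\cap e'$ such that $\bar x\cup\{b\}$ is contained in no edge. Any two points of $F$ share an edge, so $s=|\bar x|\ge2$. Put
$$A=F\setminus(\bar x\cup\{b\}),\qquad q=F-b,\qquad p^{11}=(F-x_i)_{i\le s}.$$

For $i=1,2$, minimality of $\bar x$ gives a relation tuple $\mathbf e_i$ containing $b$ and $\bar x\setminus\{x_i\}$. It omits $x_i$, so it lies in the $i$-th face and in no other face. Delete it from $p_i^1$ to obtain $p_i^0$. The four sequences $p^{\varepsilon\delta}$ are boundaries restricting to $\partial q$.

No tuple of $F$ contains $\bar x\cup\{b\}$. Hence a filling of $p^{11}$ extending $q$ would contain all tuples of $F$, which is impossible. Each of the other three boundaries is filled by $F$ with the corresponding tuples $\mathbf e_i$ deleted, and this filling extends $q$. This proves (S1).

Obtain $q'$ from $q$ by deleting one tuple whose set of entries is $e$. Since $e\supsetneq\bar x$, this changes neither the boundary nor the structure on $\bar x$. Deleting this tuple from $F$, together with the appropriate tuples $\mathbf e_i$, gives a filling of each $p^{\varepsilon\delta}$ that extends $q'$. This proves (S2), and Theorem 3.1 applies. ∎

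### Proof of Theorem C

*Sufficiency.* Put $\Lambda_j=\{0\}$ for $1<j<r$. For each sequence $P_1,\dots,P_r$, number the possible arrangements of $r$-ary relations on an increasing tuple with these point types. Give the number $0$ to an arrangement supplied by $(\dagger)$. Use these numbers as the labels of $r$-sets.

Every bound with more than one point has at least $r$ points. In every ordering of it, all $r$-subsets have nonzero labels. Take these ordered bounds as the patterns, with $k=r$.

*Necessity.* Say that *$j$-amalgamation* holds if every boundary in $j$ variables over a finite structure has a filling. Free amalgamation gives 2-amalgamation.

**Step 1: if $(\dagger)$ fails, then $r$-amalgamation fails.** Fix point types for which $(\dagger)$ fails. For each structure $G$ on $[r]$ with these point types, choose a bound $F_G\supseteq G$. Take these bounds to be disjoint outside $[r]$.

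For each $i$, freely amalgamate the structures $F_G-i$ over $[r]\setminus\{i\}$, on which they agree. The results form a boundary with variable set $[r]$. A filling would induce some $G$ on $[r]$. Every other edge omits a point of $[r]$, so the filling would contain $F_G$ as an induced substructure. This is impossible.

Let $s+1$ be least such that $(s+1)$-amalgamation fails. Then $2\le s<r$, and $s$-amalgamation holds. Take a boundary without a filling, over a finite structure $A$, and name its variables $x_1,\dots,x_s,b$. Its face omitting $b$ is a full type $q$ over $A$. Its other faces form a boundary $p^{11}$ over $A\cup\{b\}$ that restricts to $\partial q$ and kills $q$.

**Step 2: replacing a face.** Suppose that finitely many boundaries $p^\nu$ over $A\cup\{b\}$ restrict to $\partial q$ and have the same $j$-th face. We claim that this face can be replaced, by the same face type in all of them, so that they remain boundaries and none kills $q$.

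Take a copy $x_j^\nu$ of $x_j$ for each $\nu$. Form a boundary over $A\cup\{x_j^\nu\}_\nu$ in the $s$ variables $b$ and $x_i$ ($i\ne j$), as follows.

- The face omitting $b$ is the free amalgam of copies of $q$ over $A\cup\bar x\setminus\{x_j\}$.
- The face omitting $x_i$ is the free amalgam of the $i$-th faces of the $p^\nu$ over $A\cup\{b\}\cup\bar x\setminus\{x_i,x_j\}$.

These faces agree on overlaps, so $s$-amalgamation gives a filling. Its restriction to $A\cup\{b\}\cup\bar x\setminus\{x_j\}$ is the new face. Adding back $x_j^\nu$ gives a filling of the modified $p^\nu$ that extends $q$. This proves the claim.

Apply the claim to $p^{11}$ with $j=1$, obtaining $p^{01}$. Then apply it to $p^{11}$ and $p^{01}$ with $j=2$, obtaining $p^{10}$ and $p^{00}$. This gives (S1).

**Step 3: condition (S2).** Take four copies $b_{\varepsilon\delta}$ of $b$, and use $b_{\varepsilon\delta}$ in place of $b$ in $p^{\varepsilon\delta}$. For each $i$, freely amalgamate the four $i$-th faces over $A\cup\bar x\setminus\{x_i\}$. The resulting boundary has a filling by $s$-amalgamation.

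Let $q'$ be the restriction of this filling to $A\cup\bar x$. None of the four boundaries kills $q'$. Since $s<r$, the structure on $\bar x$ is determined by its point types, so $q$ and $q'$ agree there. Thus $\mathcal K$ has a switch, and Theorem 3.1 applies. ∎

### Proof of Theorem A

Regard hypergraphs as structures with one injective $r$-ary relation. The bounds of $\mathcal K$ are the non-symmetric $r$-point structures and the minimal forbidden hypergraphs. So $(\dagger)$ says that either the edge or the non-edge embeds in no minimal forbidden hypergraph.

Every minimal forbidden hypergraph contains an edge. In the first case, therefore, no hypergraph is forbidden. In the second case, all minimal forbidden hypergraphs are complete, so there is at most one. Thus $(\dagger)$ holds exactly for the classes listed in Theorem A.

These classes are finitely constrained, so they have finite degrees by Theorem C. The necessity proof of Theorem C did not use finiteness of the set of bounds, so it applies to every other class. ∎
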